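\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rk}{Remark}
\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\op[1]{\mathop{\rm #1}\nolimits}
\newcommand\Aut{\op{Aut}}
\newcommand\fr[1]{\mathfrak{#1}}
\newcommand\ca[1]{\mathcal{#1}}
\newcommand\ot{\otimes}
\newcommand\e{\varepsilon}
\newcommand\vp{\varphi}

\begin{document}

\title[Automorphism groups of closed almost complex manifolds]
{Every connected Lie group is the automorphism group of a closed almost complex manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The automorphisms of a closed almost complex manifold form a Lie group by a theorem of Boothby, Kobayashi and Wang. We prove the converse for connected groups: every connected real Lie group, linear or not, is the full automorphism group of a closed real-analytic almost complex manifold. The same holds for every real linear algebraic group, and for the group of affine transformations of every closed manifold with a linear connection.
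\end{abstract}

\maketitle

\section{Introduction and main results}

Let $J$ be an almost complex structure on a closed manifold $M$, and let $\Aut(M,J)$ be the group of diffeomorphisms preserving it. Boothby, Kobayashi and Wang \cite{BKW} showed in 1963 that this is a finite-dimensional Lie group. When the Nijenhuis tensor
$$
N_J(\xi,\zeta)=[J\xi,J\zeta]-J[J\xi,\zeta]-J[\xi,J\zeta]-[\xi,\zeta]
$$
vanishes, the group is complex \cite{BM}. In general it is not, as the action of the compact group $G_2$ on $S^6$ shows. It has been studied for homogeneous structures \cite{Wo}, it is finite for Kobayashi hyperbolic ones \cite{KO}, and bounds on its dimension come from non-degeneracy of $N_J$ \cite{Kr}. Here we solve the inverse problem: which connected Lie groups are of the form $\Aut(M,J)$?

The known realization theorems give up either compactness of the manifold or generality of the group. Every compact Lie group is the automorphism group of a bounded domain \cite{BD,SZ}. Every connected real Lie group is the automorphism group of a hyperbolic Stein manifold, by Winkelmann \cite{Wi}; see also Kan \cite{Kan}. Among closed manifolds, smooth projective varieties realize every connected complex algebraic group as the identity component of the automorphism group (Brion \cite{Br}), and every complex linear algebraic group as the full group (Florence \cite{Fl}).

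To our knowledge, the problem for closed almost complex manifolds was open even for Lie algebras. The method of \cite{Wi} perturbs a structure transversally to the orbits of a proper action, and a non-compact group has no proper action on a closed manifold. Nevertheless there is no restriction on the group.

\begin{theorem}\label{Thm1}
For every connected real Lie group $G$ there is a closed connected real-analytic almost complex manifold $(M,J)$ with $\Aut(M,J)\simeq G$ as Lie groups.
\end{theorem}

\begin{rk}
The theorem concerns the full group, not only its identity component. It includes groups without faithful representations, such as the universal cover of $Sp(2n,\R)$ or the quotient of the Heisenberg group by a central $\Z$. It also implies that every finite-dimensional real Lie algebra is the algebra of all infinitesimal automorphisms of a closed almost complex manifold.
\end{rk}

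We obtain $J$ from a more flexible kind of geometry. An {\it affine system\/} $\Sigma$ on a closed connected manifold $X$ (possibly a point) consists of
\begin{itemize}
\item real vector bundles $E_0=TX,E_1,\dots,E_k$, each with a linear connection;
\item finitely many sections of tensor products of the $E_i$ and $E_i^*$.
\end{itemize}
An automorphism of $\Sigma$ is a diffeomorphism $f$ of $X$ together with automorphisms $F_i$ of $E_i$ over $f$, where $F_0=df$, preserving all the connections and tensors.

\begin{theorem}\label{Thm2}
For every affine system $\Sigma$ there is a closed connected almost complex manifold $(M,J)$ with $\Aut(M,J)\simeq\Aut(\Sigma)$. If $\Sigma$ is real-analytic, then so is $(M,J)$.
\end{theorem}

\begin{rk}
This gives many disconnected groups. Systems over a point realize all real linear algebraic groups (Lemma \ref{L1}), in particular all compact Lie groups. Other examples are the affine group of any closed connected manifold with a linear connection, and the isometry group of any closed connected pseudo-Riemannian manifold.
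\end{rk}

Several ingredients are known. Almost complex structures acting on the second factor of a module $\fr h\ot V$ were used by Alekseevsky, Kruglikov and Winther \cite{AKW} to produce homogeneous examples. In Section \ref{S5} we take structures of this type and let them vary over a base. Translations on compact quotients $L/\Gamma$ and actions induced from cocompact subgroups are standard examples in the Zimmer program \cite{Fi,St}. Lemma \ref{L5} adapts the use of Galois conjugates in the Borel--Smale examples of Anosov automorphisms \cite{Sm}.

\section{Realization result via affine systems}\label{S2}

All our constructions preserve real-analyticity, while automorphisms are only assumed smooth. Modules are real and finite-dimensional. Algebraic groups and rational representations are defined over $\R$, and an algebraic subgroup of $GL(W)$ means its group of real points.

The connections of $\Sigma$ define an absolute parallelism on the fiber product of the frame bundles of the $E_i$. Hence $\Aut(\Sigma)$ is a Lie group acting on this product freely, with closed embedded orbits \cite[Theorem I.3.2]{Ko}. A continuous bijective homomorphism of second countable Lie groups is an isomorphism, so it will always suffice to identify automorphism groups as sets.

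We call a system {\it framed\/} if every $E_i$, including $TX$, is a product $X\times W_i$ with the trivial connection. The tensors need not be constant. An automorphism of a framed system acts on each $W_i$ by a constant matrix, so the $W_i$ are modules over $K=\Aut(\Sigma)$. We then say that $\Sigma$ is a {\it model\/} of $K$, and that the $K$-modules $W_i$ are {\it framed}.

\begin{lem}\label{L1}
Let $\Sigma$ and $\Sigma'$ be models of $K$ and $K'$, and let $\rho:K\to\prod GL(W_i)$ be the action on the modules of $\Sigma$.
\begin{enumerate}
\item[(a)] $K\times K'$ has a model containing the modules of $\Sigma$ and of $\Sigma'$.
\item[(b)] Let $W$ be a vector space and $Q\subset\prod GL(W_i)\times GL(W)$ an algebraic subgroup. Then $\{(k,w):(\rho(k),w)\in Q\}$ has a model containing $W$ and the $W_i$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Pull both systems back to $X\times X'$, and add the two projections of the tangent bundle to the tensors. A diffeomorphism preserving both factor distributions is a product map.

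(b) By Chevalley's theorem \cite[5.1]{Bo}, $Q$ is the stabilizer of a subspace $V$ in a direct sum of tensor spaces over $W$ and the $W_i$. Add the product bundles with fibers $W$ and $V$. As tensors, add the components of the inclusion of $V$.
\end{proof}

We refer to (b) as imposing an {\it algebraic condition}. Taking a graph for $Q$, we can add to a model any rational representation of the Zariski closure of $\rho(K)$ without changing the group.

A group with a model can serve as a structure group.

\begin{lem}\label{L2}
Let $\Sigma$ be an affine system on $X$, and $\ca P\to X$ a principal $K$-bundle with a connection. Suppose $K$ has a model on a manifold $Y$, with modules $W_j$. Fix finitely many tensor fields built from the $E_i$ and the $\ca P\times_KW_j$. Consider the pairs consisting of an automorphism of $\Sigma$ and an automorphism of $\ca P$ over the same diffeomorphism, which preserve the principal connection and these tensors. They form the automorphism group of an affine system on $X'=\ca P\times_KY$.
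\end{lem}

\begin{proof}
Pull back to $X'$ the bundles $E_i$ and $\ca P\times_KW_j$, with their connections and all the given tensors. The principal connection splits $TX'$ as the sum of the pull-backs of $TX$ and $\ca P\times_KW_0$, and so gives it a connection. Add the two projections to the tensors. Add also the tensors of the model, which are defined on $X'$ because they are $K$-invariant. Every pair as in the statement preserves this system.

Conversely, an automorphism of the system preserves the vertical distribution, so it covers a diffeomorphism $f$ of $X$. Its bundle maps are parallel along the connected fibers, hence descend to $X$. On each fiber it is an isomorphism between two copies of the model, so it comes from a unique $K$-map $\Phi_x:\ca P_x\to\ca P_{f(x)}$. The map $\Phi$ is smooth, because $K$ acts on the frames of the model freely with embedded orbits.

Finally, $\Phi$ preserves the horizontal distribution on $X'$ and the connections on all $\ca P\times_KW_j$. No non-zero element of $\fr k$ acts trivially both on $Y$ and on all the $W_j$. Thus $\Phi$ preserves the principal connection.
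\end{proof}

The basic framed systems come from cocompact lattices $\Gamma$ in connected Lie groups $L$. The vector fields of the left action identify $T(L/\Gamma)$ with $L/\Gamma\times\fr l$. We denote this system, with no further bundles or tensors, by $\Sigma(L,\Gamma)$. The left translation by $g$ is an automorphism of it, acting on $\fr l$ by $\op{Ad}_g$.

\begin{lem}\label{L3}
Let an automorphism $f$ of $\Sigma(L,\Gamma)$ act on $\fr l$ by the differential of $\alpha\in\Aut(L)$. Then $f(g\Gamma)=\alpha(g)\ell\,\Gamma$ for some $\ell\in L$ with $\alpha(\Gamma)=\ell\,\Gamma\ell^{-1}$. Conversely, every such pair $(\alpha,\ell)$ defines an automorphism. In particular, the automorphisms acting trivially on $\fr l$ are the right translations by the normalizer of $\Gamma$.
\end{lem}

\begin{proof}
Integrating the vector fields gives $f(gy)=\alpha(g)f(y)$. Write $f(\Gamma)=\ell\,\Gamma$ and compare the stabilizers. The converse is immediate.
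\end{proof}

\subsection{Realization result}

We proceed in four steps:

\smallskip

1. Construct cocompact lattices with no superfluous normalizer, so that Lemma \ref{L3} produces no unwanted symmetries.

2. Construct models of connected abelian groups. This lets us impose transcendental conditions such as $a=e^x$.

3. Construct models of a class of groups that are linear modulo a central torus.

4. Use such a group as the structure group in Lemma \ref{L2}, over a base which accounts for the center of a Levi subgroup of $G$.

\smallskip

They give the following statement, proved in Sections \ref{S3} and \ref{S4}.

\begin{theorem}\label{Thm3}
Every connected real Lie group is the automorphism group of a real-analytic affine system.
\end{theorem}

\subsection{Proof of Theorem \ref{Thm1}}

By Theorem \ref{Thm3} we have $G=\Aut(\Sigma)$ for a real-analytic system $\Sigma$. Theorem \ref{Thm2}, proved in Section \ref{S5}, turns $\Sigma$ into the required manifold. \qed

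\section{Self-normalizing lattices}\label{S3}

For a prime $p\ge5$ put $\zeta=e^{2\pi i/p}$ and $\eta=\zeta+\zeta^{-1}$. The field $F=F_p=\Q(\eta)$ is totally real and cyclic of degree $(p-1)/2$. Let $\fr o$ be its ring of integers and $F_\R=F\ot_\Q\R$. The numbers
$$
\eta=\zeta^{-1}\frac{\zeta^4-1}{\zeta^2-1},\qquad
\eta+1=\zeta^{-1}\frac{\zeta^3-1}{\zeta-1},\qquad
\eta-1=\zeta^{-1}\frac{\zeta^3+1}{\zeta+1}
$$
are cyclotomic units. Therefore
\begin{equation}\label{unit}
\e=\eta^2\ \text{ is a totally positive unit, and }\ \e-1\ \text{ is a unit.}
\end{equation}

Call $m$ {\it admissible\/} if $m=(p-1)/2$ for a prime $p\equiv3\bmod4$, $p\ge7$. Admissible numbers are odd, and there are arbitrarily large ones.

For such $m$ let $\tau$ generate $\op{Gal}(F/\Q)$, and choose a prime $q$ that is a primitive root modulo $p$. Consider the cyclic algebra and its order
$$
\ca D=\bigoplus_{i=0}^{m-1}F\theta^i\ \supset\ \ca O=\bigoplus_{i=0}^{m-1}\fr o\,\theta^i,
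\qquad \theta x=\tau(x)\theta,\quad\theta^m=q.
$$
Since $q$ is inert in $F$, this is a division algebra. Since $F$ is real, $\ca D\ot\R=\op{Mat}_m(\R)$. The trace is integral on $\ca O$. By Hey's theorem, the elements of reduced norm one in an order of such a division algebra form a cocompact lattice $\ca O^1\subset SL_m(\R)$; see \cite[\S6.8]{Mo}. Note that $\e\in\ca O^1$.

\begin{lem}\label{L4}
Let $k\ge1$. Let $a\in SL_m(\R)$ act on each summand of $\op{Mat}_m(\R)^k$ either by $v\mapsto av$ or by $v\mapsto va^{-1}$. Then $\ca O^1\ltimes\ca O^k$ is a self-normalizing cocompact lattice in $SL_m(\R)\ltimes\op{Mat}_m(\R)^k$.
\end{lem}

\begin{proof}
If $(a,v)$ normalizes the lattice, then $a$ maps $\ca O^k$ onto itself, so $a\in\ca O^1$. Thus $(1,v)$ also normalizes the lattice. Its commutator with $\e$ gives $\e\cdot v-v\in\ca O^k$, and $v\in\ca O^k$ by (\ref{unit}).
\end{proof}

We also need a central extension. Let $\ca H_m$ consist of the tuples $(a,u,v,c)$ with $a\in SL_m(\R)$, $u,v\in\op{Mat}_m(\R)$ and $c\in\R/\Z$, with the product
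$$
(a,u,v,c)(a',u',v',c')=(aa',\,u'+ua',\,v+av',\,c+c'+\op{tr}(uv')).
$$
The tuples with $a\in\ca O^1$, $u,v\in\ca O$ and $c=0$ form a cocompact lattice $\Delta_m$. By Lemma \ref{L4} its normalizer is $\Delta_m\times\R/\Z$.

The last lattice is solvable. Let $\fr s$ be a real semi-simple Lie algebra, and $P=AN$ the solvable part of an Iwasawa decomposition of its simply connected group.

\begin{lem}\label{L5}
There is a connected Lie group $L_0=P\ltimes I$ with a self-normalizing cocompact lattice $\Gamma_0$.
\end{lem}

\begin{proof}
The algebra $\fr n$ has a basis of restricted root vectors with rational structure constants \cite{Kam}. Multiply this basis by a suitable integer, so that the Campbell--Hausdorff product has integer coefficients. Let $\fr n_\Z$ be its $\Z$-span.

Take the cubic field $F=F_7$. Then $\Lambda=\fr n_\Z\ot\fr o$ is a lattice in $\fr n_\Z\ot F_\R=\fr n^3$, and $\exp\Lambda$ is a cocompact lattice in $N^3$. Put
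$$
A_0=\{(a_1,a_2,a_3)\in A^3:a_1a_2a_3=1\},\qquad L_0=A_0\ltimes N^3\subset P^3.
$$
The first projection $L_0\to P$ has the section $an\mapsto(an,a^{-1},1)$, so $L_0=P\ltimes I$.

Each root $\alpha$ gives a homomorphism $A_0\to F_\R^\times$. Let $\Theta\subset A_0$ be the subgroup on which all simple roots take values in $\fr o^\times$. It is a cocompact lattice by Dirichlet's unit theorem. Hence $\Gamma_0=\Theta\ltimes\exp\Lambda$ is a cocompact lattice in $L_0$.

Suppose $g=a\exp\xi$ normalizes $\Gamma_0$. Modulo the roots of height at least $2$, it acts on $\fr n^3$ as $a$ and maps the image of $\Lambda$ onto itself. So $a\in\Theta$, and we may assume $a=1$.

Let $h$ be the least height occurring in $\xi$. The commutators of $g$ with elements $\delta\in\Theta$ lie in $\exp\Lambda$, whence
$$
(\alpha(\delta)-1)\,\xi_\alpha\in\Lambda\qquad\text{for all $\delta\in\Theta$ and all $\alpha$ of height $h$.}
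$$
A restricted root is a primitive vector of the root lattice or twice such a vector. Therefore $\alpha(\Theta)$ contains the fourth power of every unit. The minimal polynomial of $\eta$ is $\mu(t)=t^3+t^2-2t-1$. The norms of $\eta^4-1$ and $(\eta-1)^4-1$ have absolute values
$$
|\mu(1)\mu(-1)|\cdot|\mu(i)|^2=13,\qquad |\mu(2)\mu(0)|\cdot|\mu(1+i)|^2=7\cdot29.
$$
So these two elements generate the unit ideal, and $\xi_\alpha\in\Lambda$. Multiplying $g$ by an element of $\Gamma_0$, we remove the components of height $h$. By induction $g\in\Gamma_0$.
\end{proof}

\section{Proof of the realization result}\label{S4}

\subsection{Abelian groups}

\begin{prop}\label{P1}
Every module over a connected abelian Lie group is framed.
\end{prop}

\begin{proof}
{\it Positive numbers.} Let $\Gamma\subset PSL_2(\R)$ uniformize a closed hyperbolic surface without non-trivial isometries, for instance a generic surface of genus 3. Then $\Gamma$ is its own normalizer in $PGL_2(\R)=\Aut(\fr{sl}_2(\R))$. An automorphism of $\Sigma(PSL_2(\R),\Gamma)$ preserves brackets, so Lemma \ref{L3} applies and shows that it is a left translation.

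Impose the condition that both root lines in $\fr{sl}_2(\R)$ are preserved. The remaining group is $\R_+$, and it acts on one of these lines by the tautological character. With Lemma \ref{L1}, we may therefore require any one-dimensional module of a model to transform by positive scalars.

\smallskip

{\it The exponential function.} Let $F=F_p$ have degree $d$. Put $V=F_\R\oplus F_\R$, $\Lambda=\fr o\oplus\fr o$ and $u(t)(v,w)=(v+tw,w)$. Let $t\in\R$ act on $V$ by $\e^tu(t)$, and set
$$
L=\R\ltimes V,\qquad\Gamma=\Z\ltimes\Lambda.
$$
On $\Sigma(L,\Gamma)$ impose the following condition: the action $\alpha$ on $\fr l=\R\oplus V$ is the identity on $\R$, and equals $a\,u(t)$ on $V$ for some $a\in\R_+^d\subset F_\R$ and $t\in\R$. Every such $\alpha$ defines an automorphism of $L$.

Write the element $\ell$ of Lemma \ref{L3} as a product $s\cdot v$ with $s\in\R$, $v\in V$. The equality $\alpha(\Gamma)=\ell\,\Gamma\ell^{-1}$ means that
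$$
a\e^{-s}u(t-s)\Lambda=\Lambda,\qquad(\e\,u(1)-1)\,v\in\Lambda.
$$
The first relation says that $a\e^{-s}\in\fr o^\times$ and that the real scalar $t-s$ lies in $\fr o$, hence in $\Z$. By (\ref{unit}) the second says that $v\in\Lambda$. So we may take $\ell=t$. The group of our system is thus
$$
\{(a,t)\in\R_+^d\times\R:\ a\e^{-t}\in\fr o^\times\},
$$
and $(a,t)$ covers the translation by $t$ under the projection $s:L/\Gamma\to\R/\Z$.

Add the product bundle with fiber $\C$, its complex structure, and the section $e^{2\pi is}$. The group is unchanged, and it acts on the new module by $e^{2\pi it}$.

Let $a_1$ and $\e_1$ be the components of $a$ and $\e$ at the given embedding $F\subset\R$, and put $x=t\log\e_1$. Then $a_1e^{-x}$ is a positive unit of $F$, and together with $x$ it determines $a$. Take the product of the systems for $p=5$ and $p=7$, and impose the algebraic conditions $a_1=a_1'$ and $x=x'$. Since $F_5\cap F_7=\Q$, we get $a_1=e^x$. The result is a model of $\R$ containing the modules
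$$
\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad e^x,\qquad e^{i\kappa x}\quad\text{for some }\kappa\ne0.
$$

\smallskip

{\it The general case.} Let $W$ be a module over $\R^k$. Start with $\R^k$ as a unipotent algebraic group over a point. For every weight $\lambda+i\lambda'$ of $W\ot\C$, add two copies of the last model, with the conditions $x=\lambda$ and $\kappa x=\lambda'$ respectively. The group is still $\R^k$. By the Jordan decomposition, its action on $W$ is a rational representation of the unipotent part and the characters $e^\lambda$, $e^{i\lambda'}$. Hence $W$ is framed.

Finally let $W$ be a module over $\R^k\times T$, where $T$ is a torus. The group $T$ is algebraic, it acts rationally, and it commutes with the Zariski closure of the image of $\R^k$. So Lemma \ref{L1} applies once more.
\end{proof}

\begin{lem}\label{L6}
Let $\rho:K\to GL(W)$ be a representation of a connected Lie group. Suppose that $\rho$ is injective on $K'=[K,K]$ and that $\rho(K')$ is an algebraic subgroup. Then $W$ is framed.
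\end{lem}

\begin{proof}
The map $\rho$ is a Lie group isomorphism of $K'$ onto a closed subgroup, so $K'$ is closed in $K$. Let $Q$ be the Zariski closure of $\rho(K)$. It normalizes $\rho(K')$, so it has a rational representation $\pi$ with kernel $\rho(K')$ \cite[5.6]{Bo}. Then $\pi\circ\rho$ descends to a representation $\pi_0$ of $K/K'$, and $k\mapsto(\rho(k),kK')$ is a bijection of $K$ onto
$$
\{(q,c)\in Q\times K/K':\ \pi(q)=\pi_0(c)\}.
$$
Now apply Proposition \ref{P1} and Lemma \ref{L1}.
\end{proof}

\subsection{Groups that are linear modulo a torus}

Let $\mathbf S$ be a simply connected semi-simple algebraic group, and $S=\mathbf S(\R)$. The group $S$ is connected by a theorem of \'E.~Cartan \cite[\S7.2]{PR}. Every representation of its Lie algebra comes from a rational representation of $\mathbf S$.

Consider $\tilde H=R\ltimes\!\!\!\!\!\phantom{S}$\hspace{-1.2em}\phantom{$\ltimes$}\,, more precisely a semi-direct product $\tilde H=R\rtimes S$ with $R$ simply connected and solvable. The subgroup $U=[\tilde H,R]$ is simply connected and acts unipotently in every module. The commutator subgroup $H'=U\rtimes S$ is the group of real points of an algebraic group $\mathbf U\rtimes\mathbf S$, on which every $\tilde H$-module is rational. The quotient $\tilde H/H'$ is a vector group.

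\begin{prop}\label{P2}
Let $H=\tilde H/\Lambda$ with $\Lambda$ discrete and central. Suppose $H$ has a module $W^\flat$ on which $U$ acts trivially and the algebraic group $\mathbf S$ acts faithfully. Then every $H$-module $W$ is framed.
\end{prop}

\begin{proof}
{\it Making $\Lambda$ unipotent.} By Ado's theorem, $\tilde H$ has a complex module $V$ that is faithful for its Lie algebra. Decompose $V=\bigoplus V_\lambda$ into joint generalized eigenspaces of $\Lambda$. On $\bigoplus\op{End}(V_\lambda)$ the group $\Lambda$ acts unipotently. The group $U$ acts there faithfully, because a unipotent scalar is trivial.

Let $\sigma$ be the sum of this module, of $W$, of $W^\flat$, and of a faithful unipotent representation of $\tilde H/H'$. Then $\sigma$ is faithful on $\mathbf U\rtimes\mathbf S$, so it embeds $H'$ as a closed subgroup. Because of the last summand, it embeds $\tilde H$ as a closed subgroup too. We identify $\tilde H$ with its image.

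Let $Q$ and $\ca Z$ be the Zariski closures of $\tilde H$ and $\Lambda$. Since $\Lambda$ is unipotent, $\ca Z$ is a central vector subgroup of $Q$, and $\Lambda$ is a lattice in it. A central unipotent element of $\mathbf U\rtimes\mathbf S$ lies in $\mathbf U$, so $H'\cap\ca Z=U\cap\ca Z$. Let $T$ be the closure of the image of this vector group in $H$. It is a subtorus of $\ca Z/\Lambda$. Put $K=H/T$.

\smallskip

{\it A model of $K$.} The group $\ca Z$ acts trivially on $W$. So $Q$ has a rational representation $\rho$ with kernel $\ca Z$ that contains $W$ as a summand. It defines a representation of $K$, which is injective on $[K,K]$ by the definition of $T$. Moreover
$$
\rho([K,K])\simeq\bigl(U/(U\cap\ca Z)\bigr)\rtimes S
$$
is the full group of real points of the image of $\mathbf U\rtimes\mathbf S$. By Lemma \ref{L6}, $K$ has a model containing $\rho$.

\smallskip

{\it Restoring $T$.} Let $\chi$ run through a basis of the characters $T\to\R/\Z$. Extend $\chi$ to $\ca Z/\Lambda$, and lift it to a linear form $\lambda:\ca Z\to\R$ with $\lambda(\Lambda)\subset\Z$. A torsor under a vector group over an affine variety is trivial. Applying this to $Q\to Q/\ca Z$, we find a regular function $\phi$ on $Q$ with
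$$
\phi(qz)=\phi(q)+\lambda(z),\qquad z\in\ca Z.
$$

Let $V_\chi$ be the span of $1$ and the right translates of $\phi$. On this rational $Q$-module, $z$ acts by $\psi\mapsto\psi+\lambda(z)\nu(\psi)\cdot1$. Here $\nu$ is a $Q$-invariant linear form with $\nu(\phi)=1$ and $\nu(1)=0$. In a basis $(1,\dots,\phi)$ adapted to $\ker\nu$, the group $Q$ acts by matrices
$$
\begin{pmatrix}1&u&c\\0&a&v\\0&0&1\end{pmatrix},
$$
and $z\in\ca Z$ has $a=1$, $u=v=0$, $c=\lambda(z)$.

Enlarge $a$ by the diagonal block $(\det a)^{-1}$ and an identity block, so that $a\in SL_m(\R)$ with $m$ admissible. Regard $u$ as the first row and $v$ as the first column of otherwise zero $m\times m$ matrices. We obtain a homomorphism $j_\chi:H\to\ca H_m$ whose restriction to $T$ is $\chi$. The representation $\op{Ad}\circ j_\chi$ comes from a rational representation of $Q/\ca Z$.

Multiply the model of $K$ by one system $\Sigma(\ca H_m,\Delta_m)$ for each $\chi$. Impose the algebraic conditions that the action on the corresponding Lie algebra equals $\op{Ad}\circ j_\chi$. The normalizer of $\Delta_m$ is $\Delta_m\times\R/\Z$. So by Lemma \ref{L3} the resulting group is an extension of $K$ by $\prod_\chi\R/\Z$. The group $H$ maps to it, inducing isomorphisms on $T$ and on $K$. Thus we have a model of $H$, to which we can add the summand $W$ of $\rho$.
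\end{proof}

\subsection{Proof of Theorem \ref{Thm3}}

Write $G=\tilde G/\Pi$, where $\tilde G=R_0\rtimes\tilde S$ is a Levi decomposition of the universal cover. Let $\mathbf S$ be the simply connected algebraic group with the Lie algebra $\fr s$ of $\tilde S$, and $S=\mathbf S(\R)$. The action of $\tilde S$ on $R_0$ factors through $S$. Put $G_1=R_0\rtimes S$. Then $\tilde G$ is the fiber product
\begin{equation}\label{fib}
\tilde G=\{(s,g)\in\tilde S\times G_1:\ \bar s=\bar g\},
\end{equation}
where the bar denotes the image in $S$.

The center $Z$ of $\tilde S$ is finitely generated. Embed it as a cocompact discrete subgroup of a connected abelian Lie group $C$. By (\ref{fib}), $\Pi$ is a discrete central subgroup of $Z\times G_1\subset C\times G_1$. Define the connected groups
$$
K=(C\times G_1)/\Pi,\qquad\hat G=(\tilde S\times K)/\{(z,z^{-1}):z\in Z\}.
$$
We write elements of $\hat G$ as $[s,c,g]$.

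\smallskip

{\it $G$ is a stabilizer in $\hat G$.} Let $\varrho$ be a faithful holomorphic representation of $\mathbf S(\C)$, and decompose its space as $\bigoplus W_\omega$ by the characters $\omega$ of $Z$. These characters have finite order; extend them to characters of $C$. Let $\hat G$ act on $\op{End}(W_\omega)$ by
$$
[s,c,g]\cdot\psi=\omega(c)\,\varrho(\bar s)\,\psi\,\varrho(\bar g)^{-1}.
$$
This is well defined, since both $(z,z^{-1},1)$ and the elements $(1,z,g)$ with $(z,g)\in\Pi$ act trivially. Let $W'$ be a faithful module of the torus $C/Z$, and let $\hat G$ act on $\op{End}(W')$ by left multiplication through $c$.

Let $\ca V$ be the sum of these modules, and $v_0\in\ca V$ the sum of their identity endomorphisms. If $[s,c,g]$ fixes $v_0$, then $c\in Z$, so we can choose a representative with $c=1$. The remaining condition is $\bar s=\bar g$. Thus the stabilizer of $v_0$ is the image of $\tilde G$ under $(s,g)\mapsto[s,1,g]$. The kernel of this map is $\Pi$, whence
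\begin{equation}\label{stab}
\hat G_{v_0}\simeq G.
\end{equation}

\smallskip

{\it The structure group.} Let $P=AN\subset\tilde S$. The group $H=P\times K$ embeds in $\hat G$ as the preimage of $AN\subset\tilde S/Z$, so it is closed and cocompact. It is a quotient of $(P\times\tilde C\times R_0)\rtimes S$ by a discrete central subgroup, where $\tilde C$ is the universal cover of $C$.

Let $P$ act trivially on $W^\flat=\bigoplus W_\omega$, and let $(c,g)$ act on $W_\omega$ by $\omega(c)^{-1}\varrho(\bar g)$. This $H$-module satisfies the hypothesis of Proposition \ref{P2}. Hence every $H$-module is framed.

\smallskip

{\it The system.} Take $L_0=P\ltimes I$ and $\Gamma_0$ from Lemma \ref{L5}. Let $h=(p,k)\in H$ act on
$$
\ca P=\hat G\times L_0/\Gamma_0\qquad\text{by}\qquad(g,y)\,h=(gh,p^{-1}y).
$$
Then $\ca P$ is a principal $H$-bundle over the closed connected manifold $X=\ca P/H$.

The group $\hat G\times L_0$ acts on $\ca P$ on the right by the same formula. This action is transitive with discrete stabilizer $\Gamma_0$, so it defines an $H$-equivariant parallelism $\vartheta:T\ca P\to\hat{\fr g}\oplus\fr l_0$. We have $\hat{\fr g}=\fr s\oplus\fr k$ and $\fr l_0=\fr p\ltimes\fr i$. With $\fr h$ embedded diagonally, this gives the $H$-invariant decomposition
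$$
\hat{\fr g}\oplus\fr l_0=\fr h\oplus\fr m,\qquad\fr m=\fr s\oplus\fr i.
$$
The component $\vartheta_{\fr h}$ is a principal connection. The component $\vartheta_{\fr m}$ is an isomorphism $TX\to\ca P\times_H\fr m$, and it gives $TX$ a connection.

Apply Lemma \ref{L2} with two tensors: this isomorphism, and the section $(g,y)\mapsto g^{-1}v_0$ of $\ca P\times_H\ca V$. An automorphism of $\ca P$ preserving the connection and the first tensor preserves $\vartheta$. It therefore commutes with the action of $\hat G\times L_0$. As $\Gamma_0$ is self-normalizing, it has the form $(g,y)\mapsto(g_0g,y)$. Conversely, every such map preserves $\vartheta$. It preserves the second tensor if and only if $g_0v_0=v_0$. By (\ref{stab}), the resulting affine system has automorphism group $G$. \qed

\section{Almost complex structures from affine systems}\label{S5}

Here we prove Theorem \ref{Thm2}. We first pass to a manifold whose tangent bundle contains each of its building blocks with a large even multiplicity. Then we vary the complex structure on the multiplicity spaces.

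\subsection{Symmetries via endomorphism fields}

Consider a closed connected manifold $\hat X$ with the following data:
\begin{equation}\label{dec}
T\hat X=\bigoplus_{\alpha=1}^3\ca U_\alpha\ot\R^{2s_\alpha},\quad s_\alpha>\op{rk}\ca U_\alpha,
\qquad A_1,\dots,A_l\in\Gamma(\op{End}T\hat X),
\end{equation}
where each $A_i$ vanishes on the first summand and takes values in it. The algebra $\ca B=\bigoplus_\alpha\op{End}(\R^{2s_\alpha})$ acts on $T\hat X$. A {\it symmetry\/} of (\ref{dec}) is a diffeomorphism whose differential commutes with $\ca B$ and with the $A_i$.

\begin{prop}\label{P3}
For every affine system $\Sigma$, the group $\Aut(\Sigma)$ is the symmetry group of some data of the form {\rm(\ref{dec})}.
\end{prop}

\begin{proof}
{\it Preparing the system.} We modify $\Sigma$ without changing its group. Let $\delta=|\det TX|^{-1/2}$, and let $\nu$ be the canonical parallel section of $(\det TX)^{2}\ot\delta^{4}$. Apply Lemma \ref{L2} to the $\R_+$-bundle of positive elements of $\delta$, with the tensor $\nu$ and the model $PSL_2(\R)/\Gamma$ of $\R_+$. Every automorphism of $\Sigma$ has exactly one lift preserving $\nu$, so the group stays the same. The new vertical bundle has an invariant parallel volume form.

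Thus we may assume that $\Sigma$ contains a line bundle $\delta$ and a positive parallel section $\nu$ of $(\det TX)^2\ot\delta^4$. We may also assume that $\dim X$ is odd. Otherwise multiply by a circle, and add its coordinate functions $\cos$ and $\sin$ and the two tangent projections to the tensors.

Next add the trivial line bundle, the duals, and enough tensor products for every tensor of $\Sigma$ to become a section of one of the $E_i$. The new bundles transform in the induced way once we require invariance of the section $1$, of the pairings $E_a\times E_a^*\to\R$, and of the products $E_a\times E_b\to E_a\ot E_b$. Put
$$
E'=\delta\oplus\bigoplus_i(E_i\oplus E_i^*)\oplus\R^j,\qquad E=TX\oplus E'\oplus E'.
$$
Choose $j\ge1$ so that $m=\op{rk}E$ is admissible. The bundle $E$ has the direct sum connection $\nabla$. The section $\nu$ gives a parallel reduction of its frame bundle to a principal bundle $\ca F$ with structure group $SL^\pm_m(\R)=\{\det=\pm1\}$.

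An automorphism of $\Sigma$ is now the same as an automorphism $F$ of $(E,\nabla)$, over a diffeomorphism $f$, which equals $df$ on the first summand and preserves finitely many sections, endomorphisms and bilinear maps. The endomorphisms are the projections and the identifications of repeated summands.

All these tensors can be written as bilinear maps. Let $\theta$ be a coordinate on $\R^j$. Replace a section $\tau$ by $\theta\ot\theta\ot\tau$ and an endomorphism $A$ by $\theta\ot A$, and include $\theta\ot\op{id}$, whose invariance is that of $\theta$. We obtain bilinear maps $\beta_1,\dots,\beta_n:E\times E\to E$ with
\begin{equation}\label{aut}
\Aut(\Sigma)=\{(f,F):\ F_*\nabla=\nabla,\ F_*\beta_i=\beta_i,\ F|_{TX}=df\}.
\end{equation}
Since $\nu$ is among the encoded tensors, any isomorphism $E_x\to E_{x'}$ preserving the $\beta_i$ preserves $\ca F$.

\smallskip

{\it The manifold.} Let
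$$
Y_k=\bigl(SL_m(\R)\ltimes\op{Mat}_m(\R)^k\bigr)\big/\bigl(\ca O^1\ltimes\ca O^k\bigr),
$$
with the action by left multiplication. As $m$ is odd, $SL_m^\pm(\R)=SL_m(\R)\times\{\pm1\}$. This group acts on $Y_k$, with $-1$ acting through $(a,v)\mapsto(a,-v)$. Its action on the framing is the natural one on $\fr{sl}_m(\R)\oplus(\R^m)^{km}$. Put $s=m^2$ and
$$
\hat X=\ca F\times_{SL_m^\pm(\R)}\bigl(Y_2\times Y_1^{\,2s-1}\bigr).
$$
Using the connection, and omitting pull-backs, we get
$$
T\hat X=TX\oplus\fr{sl}(E)^{2s}\oplus E^{(2s+1)m}.
$$
The bundles $\ca U_1=\fr{sl}(E)$, $\ca U_2=TX$ and $\ca U_3=E'$ occur here with multiplicities
$$
2s,\qquad(2s+1)m+1,\qquad2(2s+1)m.
$$
These are even, and they satisfy the inequalities in (\ref{dec}).

For each $\beta_i$ take two maps from one copy of $E$ to one copy of $\fr{sl}(E)$. They send $\xi$ to the trace-free parts of $\beta_i(\xi,\cdot)$ and of $\beta_i(\cdot,\xi)$. Extended by zero, these are the fields $A_1,\dots,A_{2n}$. The two maps determine $\beta_i$, because an identity $a(\xi)\zeta=b(\zeta)\xi$ forces $a=b=0$. The group $\Aut(\Sigma)$ acts on $\hat X$ effectively by symmetries.

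\smallskip

{\it There are no other symmetries.} Let $\vp$ be a symmetry. Then $d\vp$ preserves every summand above, and has the same block on all copies of one bundle. In particular $\vp$ covers a diffeomorphism $f$ of $X$, and on each fiber it is a product of $2s$ maps.

Each factor of the fiber contributes a copy of $\fr{sl}(E)$ and copies of $E$. The blocks of $d\vp$ on them depend only on the point of that factor. The blocks of different factors coincide, so they are constant on the fiber over $x$. Denote them by
$$
\Psi_x:\fr{sl}(E_x)\to\fr{sl}(E_{f(x)}),\qquad F_x:E_x\to E_{f(x)}.
$$
Since $\vp$ preserves the brackets of the framing fields, $\Psi_x(a)F_x=F_xa$. Thus $\Psi_x$ is conjugation by $F_x$.

Commutation with the $A_i$ now shows that $F_x$ preserves the $\beta_i$, and therefore $\ca F$. So $F_x$ induces a diffeomorphism between the fibers of $\hat X$, and it acts on the framing in the same way as $\vp$. By Lemmas \ref{L3} and \ref{L4} it coincides with $\vp$.

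Hence $\vp$ is induced by the bundle automorphism $F$, which is smooth because it is a block of $d\vp$. As $\vp$ preserves the horizontal distribution, $F$ preserves $\nabla$. The block of $d\vp$ on the horizontal copy of $TX$ is $df$, so $F|_{TX}=df$. By (\ref{aut}) we conclude that $\vp\in\Aut(\Sigma)$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm2}}

By Proposition \ref{P3} it remains to realize the symmetry group of the data (\ref{dec}).

Identify $\R^{2s_\alpha}$ with $\C^{s_\alpha}$, and let $J_0\in\ca B$ be the resulting complex structure. For a complex structure $J\in\ca B$, let $\ca K(J)\subset\ca B$ be the space of elements anticommuting with $J$. The inequalities in (\ref{dec}) enter through the following fact.

\begin{lem}\label{L7}
For every non-zero $J$-invariant subspace $\Xi\subset T_x\hat X$, the space of restrictions $\ca K(J)|_\Xi$ has dimension greater than $\dim\Xi$.
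\end{lem}

\begin{proof}
Let $V_\alpha\subset\R^{2s_\alpha}$ be the smallest $J$-invariant subspaces with $\Xi\subset\bigoplus\ca U_\alpha\ot V_\alpha$. An element of $\ca K(J)$ vanishes on $\Xi$ exactly when it vanishes on all the $V_\alpha$. Counting real dimensions,
$$
\dim\ca K(J)|_\Xi=\sum s_\alpha\dim V_\alpha>\sum\op{rk}\ca U_\alpha\cdot\dim V_\alpha\ge\dim\Xi.\qedhere
$$
\end{proof}

\smallskip

{\it The structure.} Let $B=B'\times B''$, where $B'$ and $B''$ are products of sufficiently many curves of genus 3. Choose all the curves pairwise non-isomorphic and without automorphisms. A biholomorphism of $B$ lifts to the polydisc, hence permutes the factors, and so is trivial. Denote the complex structure of $B$ by $j$. As $B'$ and $B''$ are projective, they carry real-analytic functions with any prescribed 1-jet at a point.

Choose functions $\phi_1,\dots,\phi_l$ on $B'$ which vanish at a point $b_0'$ and have independent differentials there. Put $g=1+\sum\phi_iA_i$. This operator is invertible, since $A_iA_k=0$.

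Choose a point $b_0''\in B''$ and a linear surjection $\mu:T_{b_0''}B''\to\ca K(J_0)$ with $\mu(jv)=-J_0\mu(v)$. Take an analytic map $h:B''\to\ca K(J_0)$ such that $h(b_0'')=0$ and $I=e^hJ_0e^{-h}$ has differential $\mu$ at $b_0''$. Define
$$
M=\hat X\times B,\qquad J=J_b\oplus j,\qquad J_b=g(b')\,I(b'')\,g(b')^{-1}\quad\text{for }b=(b',b'').
$$
If $f$ is a symmetry of (\ref{dec}), then $f\times\op{id}$ preserves $J$. We show that every $\vp\in\Aut(M,J)$ has this form.

\smallskip

{\it The Nijenhuis tensor.} The projection $M\to B$ is holomorphic and $j$ is integrable, so $N_J$ takes values in $T\hat X$. For $v,w\in TB$ and $\xi\in T\hat X$ the definition of $N_J$ gives
\begin{equation}\label{nij}
N_J(v,w)=0,\qquad N_J(v,\xi)=D(v)\xi,\quad\text{where } D(v)=\partial_{jv}J_b-J_b\,\partial_vJ_b.
\end{equation}
For $v\in TB''$ we have $D(v)=g\,(\partial_{jv}I-I\partial_vI)\,g^{-1}$, and the middle factor lies in $\ca K(I)$. At $b_0''$ this factor equals $-2J_0\mu(v)$, so it runs through all of $\ca K(I)$. By analyticity the same is true on a dense open subset of $B''$. Thus there is a dense open set $B^\circ\subset B$ with
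\begin{equation}\label{onto}
D(TB)\supset g\,\ca K(I)\,g^{-1}\qquad\text{on }\hat X\times B^\circ.
\end{equation}

\smallskip

{\it $\vp$ preserves every fiber.} The space $\ca K(I)$ contains invertible elements. So by (\ref{onto}) the image of $N_J$ is all of $T\hat X$ on a dense set. Hence $d\vp$ preserves $T\hat X$ there, and by continuity everywhere. Thus $\vp$ covers a biholomorphism of $B$, which must be the identity. We can write $\vp(x,b)=(f_b(x),b)$.

\smallskip

{\it $f_b$ does not depend on $b$.} At a point of $\hat X\times B^\circ$ write $d\vp(v)=v+\xi(v)$ for $v\in TB$. The map $\xi:TB\to T\hat X$ is complex linear; let $\Xi$ be its image. For $v\in\ker\xi$ and any $w\in TB$, formula (\ref{nij}) gives
$$
0=d\vp\,N_J(v,w)=N_J(v,w+\xi(w))=D(v)\,\xi(w).
$$
So the linear map $v\mapsto D(v)|_\Xi$ vanishes on $\ker\xi$, and its rank is at most $\dim\Xi$. If $\Xi\ne0$, this contradicts (\ref{onto}) and Lemma \ref{L7} applied to $g^{-1}\Xi$. Hence $\xi=0$ on a dense set, and $\vp=f\times\op{id}$.

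\smallskip

{\it $f$ is a symmetry.} The map $f$ preserves $J_b$ for every $b$. Taking $b'=b_0'$, we see that $df$ commutes with all the $I(b'')$. Differentiating at $b_0''$, it commutes with $\ca K(J_0)$. This space generates the algebra $\ca B$, so $df$ commutes with $\ca B$.

Differentiating at $b_0'$ shows that $f$ preserves all the fields $[A_i,I(b'')]$. So $A_i-f_*A_i$ commutes with every $I(b'')$, and hence with $\ca B$. In particular it commutes with the projection onto the first summand of (\ref{dec}). It also vanishes on that summand and takes values in it, so it is zero. Thus $f$ is a symmetry of (\ref{dec}), and Theorem \ref{Thm2} is proved. \qed

\section{Concluding remarks}

Theorem \ref{Thm1} shows that the theorem of Boothby, Kobayashi and Wang is the only restriction on connected automorphism groups of closed almost complex manifolds. Non-integrability of our structures is unavoidable: by \cite{BM}, an integrable $J$ can realize $G$ only if $G$ is a complex Lie group.

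Connectedness cannot simply be omitted. By a theorem of Mann and Su \cite{MS}, the rank of an elementary abelian $2$-group acting effectively on a given closed manifold is bounded. So an infinite direct sum of groups $\Z_2$ is not of the form $\Aut(M,J)$. On the other hand, infinitely many components do occur: Theorem \ref{Thm2} applied to a flat torus gives $\mathbb T^n\rtimes GL_n(\Z)$. We do not know whether every Lie group with finitely many components occurs. The proof of Proposition \ref{P2} uses that the torus $T$ is central, and this can fail for disconnected groups.

Our manifolds have very large dimension, and we have not tried to reduce it. The least dimension in which a given group can be realized remains to be found.

\end{document}
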